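# Shifted QR decouples every matrix: cubic shifts and a deterministic Schur decomposition with logarithmic precision

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one deterministic shifting strategy, of degree at most three, for which the Hessenberg QR iteration decouples every complex matrix. For a matrix of order $n$ and norm at most one, it produces a subdiagonal entry of modulus at most $\delta$ after $O(n^2\log(2/\delta))$ operations in total. There is no assumption on the eigenvalues or eigenvectors, and no preliminary perturbation. A floating-point version computes a Schur decomposition of any matrix with backward error $\delta$, deterministically, in $O(n^3\log(n/\delta))$ operations with $O(\log(n/\delta))$ bits of precision. The shifts are chosen from a one-row sketch of inverse iteration, by a search over equilateral triangles whose potential doubles in every round.

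## 1. Introduction

Norms are Euclidean or spectral, and $A-w$ means $A-wI$. A QR step on an upper Hessenberg matrix $H$, with monic shift polynomial $p$, is

$$p(H)=QR,\qquad \widehat H=Q^*HQ .$$

A *shifting strategy* chooses $p$ as a function of $H$. Put $\mu(H)=\min_j|h_{j+1,j}|$. When $\mu(H)$ is small, $H$ splits into two smaller problems at the price of a small backward error.

Is there a strategy that provably and rapidly makes $\mu$ small on nonsymmetric matrices? This question goes back to the 1960s. It was asked in various forms by Parlett, Moler, Demmel and Smale; see [3, Question 1] for the history.

### 1.1 Previous results

**Convergence of QR.** For Hermitian matrices, Wilkinson's shift converges globally [16] and reaches $\mu\le\delta\|H\|$ in $O(\log(1/\delta))$ steps [9].

The best general result is due to Banks, Garza-Vargas and Srivastava [3]. It requires a diagonalizable matrix and a known bound $B$ on its eigenvector condition number. It takes $O(\log(1/\delta))$ steps of degree $k=O(\log B\log\log B)$, each costing $O(n^2k\log k)$ operations. With constant degree, the cost becomes polynomial in $B$. The authors note that this does not give a single strategy for all matrices. They handle general input by perturbing it randomly.

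**Complexity of the eigenproblem.** Write $L=\log(n/\delta)$, where $\delta$ is the backward error. The randomized bounds below are for a fixed failure probability.

| Source | Deterministic | Operations | Bits of precision |
|---|---|---|---|
| Banks, Garza-Vargas, Kulkarni, Srivastava [2] | no | nearly matrix multiplication time | $O(L^4\log n)$ |
| Banks, Garza-Vargas, Srivastava [4, 5] | no | $O(n^3L^2\log^2L)$, plus small subproblems | $O(L^2\log L)$, more on the subproblems |
| Colbrook [7] | no | $O(n^3L^2)$ | $O(L)$ |
| Colbrook [8] | yes | $n^3L^{O(1)}$ | exact arithmetic |
| **Theorem 2** | **yes** | $O(n^3L)$ | $O(L)$ |

The paper [7] solves Problem 3.3 of [1], which asks for a randomized algorithm with logarithmic precision. The paper [8] derandomizes the initial perturbation in a model where arithmetic on numbers of any length has unit cost. The arithmetic bounds for characteristic-polynomial methods [14] also assume exact arithmetic. To my knowledge, no deterministic floating-point algorithm with $n^3L^{O(1)}$ operations was known, even with $L^{O(1)}$ bits.

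### 1.2 New results

Operations are field operations, comparisons and real square roots. All implied constants are absolute.

**Theorem 1 (exact arithmetic).** *There is a deterministic shifting strategy, with shifts of degree one or three, that has the following property. For every $n\ge2$ and every Hessenberg $H_0\in\mathbb C^{n\times n}$ with $\|H_0\|\le1$, the QR iterates satisfy*

$$\mu(H_{t+1})\le\tfrac12\,\mu(H_t)^2\qquad\text{as long as }\mu(H_t)>0 .$$

*For every $0<\delta<1$, the iteration reaches $\mu(H_t)\le\delta$ within $\lceil\log_2\log_2(2/\delta)\rceil$ steps. The total cost up to that point, including the computation of the shifts, is $O(n^2\log(2/\delta))$.*

The total cost is that of $O(\log(2/\delta))$ ordinary QR sweeps, the number guaranteed for Hermitian matrices. If no norm bound is known, one can scale by the Frobenius norm. This changes $\delta$ by a factor of at most $\sqrt n$.

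The second theorem uses the floating-point model of [4, 7]: each real operation has relative error at most the unit roundoff, and there is no overflow or underflow.

**Theorem 2 (floating point).** *There is a deterministic algorithm that, given $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ and $0<\delta<1/2$, returns $U$ and an upper triangular $T$ such that*

$$\|A-UTU^*\|\le\delta,\qquad\|U^*U-I\|\le\delta .$$

*It uses $O(n^3\log(n/\delta))$ operations and $O(\log(n/\delta))$ mantissa bits.*

Compared with [7], this removes the randomness and saves a factor $L$ in the operation count, at the same order of precision.

### 1.3 The idea

We phrase the method in terms of the *sketched inverse iteration* of Grigori, Park and Simunec [11, Theorem 3.1]. They replace the inner product in the Jacobi–Davidson correction equation by $(Sx)^*(Sy)$. If $\|Su\|=1$, then for an arbitrary shift $w$ the correction $t$ satisfies

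$$u+t=\alpha\,(A-w)^{-1}u,\qquad \alpha^{-1}=(Su)^*S(A-w)^{-1}u,$$

whenever these expressions are defined. So the sketch affects only a scalar, and the shift may be chosen freely. They use this to prove local convergence.

Our aim is global convergence. We keep $u$ fixed, take a sketch with one row and $Su=1$, and choose all shifts from the scalars

$$F(w)=\alpha^{-1}=S(A-w)^{-1}u. \tag{1}$$

Such a sketch is not a subspace embedding. That does not matter, because a large sketch still certifies a large vector. The function (1) also underlies contour-integral eigensolvers [15], but we will not need a contour that avoids the pseudospectrum.

**Theorem 3 (global sketched inverse iteration).** *Let $\|A\|\le1$ and $\|u\|=1$. Let $S$ be a row vector with $Su=1$, put $s=\|S\|$, and let $0<\eta\le1/2$. With $O(\log(s/\eta))$ evaluations of $F$ and $O(\log(s/\eta))$ further operations, a deterministic algorithm either hits an eigenvalue of $A$ exactly, or finds the roots of a monic polynomial $p$ of degree $d\in\{1,3\}$ with*

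$$\|p(A)^{-1}u\|\ge\eta^{-d}.$$

*In the latter case, at most three more solves give a unit vector $z$ and a root $\lambda$ of $p$ with $\|(A-\lambda)z\|\le\eta$.*

The proof rests on Lemma 4, which holds for every function $F$, analytic or not. It therefore applies directly to computed values of (1), even when they have no correct digits. This removes the need for the forward stability that drives the precision requirement in [4].

**Scope.** The constants are very large and have not been optimized, so these are complexity results and not a practical proposal. The shifts are complex. As in [3], they are chosen with the help of trial computations on the whole matrix. Nothing is claimed about the Francis or Wilkinson shifts. Theorem 2 produces a Schur form, not a well-conditioned eigenvector basis.

## 2. A doubling lemma

Let $\omega=e^{2\pi i/3}$. A *triangle* is a pair $(c,r)$ of complex numbers with $r\ne0$. Its vertices are $w_k=c+\omega^kr$ for $k=0,1,2$. For a function $F$ defined at the vertices, put

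$$\varphi(c,r)=\frac13\sum_{k=0}^2\omega^kF(c+\omega^kr),\qquad \Phi(c,r)=\frac{|\varphi(c,r)|}{|r|^{3/2}} .$$

The potential $\Phi$ is unchanged when $r$ is replaced by $\omega r$. The expression $\varphi$ is a discrete Cauchy–Riemann operator of the kind studied in [10].

The exponent $3/2$ is explained by two examples. For $F(z)=\bar z$ we have $\varphi=\bar r$, so shrinking the triangle increases $\Phi$. For $F(z)=z^2$ we have $\varphi=r^2$, so enlarging it increases $\Phi$. We show that a move of one of these two kinds always succeeds.

Let $\Omega$ be the closed regular hexagon with vertices $16e^{\pi ij/3}$. Tile it by the equilateral triangles of side $1/600$ of the lattice $\frac1{600}\mathbb Z[\omega]$. Let $\Lambda$ be the set of vertices of this tiling. It is a fixed set of fewer than $3\cdot10^8$ points, and it contains $1,\omega,\omega^2$.

The *neighbours* of the triangle $(0,1)$ are:

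- all the tiles;
- the triangles $(0,z)$ with $z\in\Lambda\cap\partial\Omega$.

The neighbours of $(c,r)$ are the images of these under $z\mapsto c+rz$. All their vertices lie in $c+r\Lambda$.

**Lemma 4.** *For every function $F:c+r\Lambda\to\mathbb C$, some neighbour $(c',r')$ of $(c,r)$ satisfies $\Phi(c',r')\ge2\Phi(c,r)$.*

*Proof.* An affine change of variable multiplies all potentials by the same factor, so assume $(c,r)=(0,1)$. Let $K$ be the largest potential of a neighbour. Let $f$ be the continuous function on $\Omega$ that equals $F$ on $\Lambda$ and is real-affine on each tile.

*Step 1: $f$ is nearly holomorphic.* On a tile $(c',r')$, write $f(z)=a+bz+\gamma\bar z$. Then $\varphi(c',r')=\gamma\,\overline{r'}$. Since $|r'|=1/(600\sqrt3)<1/1024$,

$$|\gamma|=\Phi(c',r')\,|r'|^{1/2}\le K/32 .$$

The function $f$ is Lipschitz, and its weak derivative $\bar\partial f$ is the piecewise constant function $\gamma$. Define the Cauchy transform

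$$E(z)=\frac1\pi\int_\Omega\frac{\gamma(\zeta)}{z-\zeta}\,dA(\zeta),$$

where $dA$ is area measure. It is continuous, and $\bar\partial E=\gamma$ in the sense of distributions. By Weyl's lemma, $g=f-E$ is holomorphic in the interior of $\Omega$. It is continuous on $\Omega$.

*Step 2: symmetrization.* For a function $h$ on $\Omega$, put

$$\Pi h(z)=\frac13\sum_{k=0}^2\omega^kh(\omega^kz).$$

The operator $\Pi$ preserves holomorphy and annihilates $1$ and $z$. Hence $\Pi g(z)/z^2$ is holomorphic in the interior of $\Omega$.

We have $\frac13\sum_k\omega^k/(\omega^kz-\zeta)=z^2/(z^3-\zeta^3)$. For $z\neq0$, the substitution $\zeta=z\xi$ therefore gives

$$|\Pi E(z)|\le\frac K{32}\,|z|\,J,\qquad J=\frac1\pi\int_{\mathbb C}\frac{dA(\xi)}{|1-\xi^3|}.$$

By Parseval's identity, the mean of $|1-\xi^3|^{-2}$ on the circle $|\xi|^2=t\neq1$ is $|1-t^3|^{-1}$. By Cauchy–Schwarz,

$$J\le\int_0^\infty\frac{dt}{\sqrt{|1-t^3|}}\le\int_0^1\frac{dt}{\sqrt{1-t^2}}+\int_1^\infty\frac{dt}{t\sqrt{t-1}}=\frac{3\pi}2 .$$

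Thus

$$|\Pi E(z)|\le0.15\,K|z|. \tag{2}$$

*Step 3: the maximum principle.* At a point $z\in\Lambda\cap\partial\Omega$,

$$|\Pi f(z)|=|\varphi(0,z)|\le K|z|^{3/2}\le64K.$$

The tiling is invariant under multiplication by $\omega$, so $\Pi f$ is affine on each boundary edge. Hence $|\Pi f|\le64K$ on all of $\partial\Omega$. Also $|z|\ge8\sqrt3$ on $\partial\Omega$. The maximum principle for $\Pi g(z)/z^2$, together with (2), gives

$$|\Pi g(1)|\le\frac{64K}{192}+\frac{0.15K}{8\sqrt3}\le0.345\,K .$$

Finally,

$$\Phi(0,1)=|\Pi f(1)|\le|\Pi g(1)|+|\Pi E(1)|\le0.495\,K\le K/2.\qquad\blacksquare$$

## 3. Exact arithmetic

### Proof of Theorem 3

For a triangle $(c,r)$, let $p_{c,r}(z)=(z-c)^3-r^3$. Its roots are the vertices $w_k$, and

$$\frac1{p_{c,r}(z)}=\frac1{3r^2}\sum_{k=0}^2\frac{\omega^k}{z-w_k}.$$

For the function (1), it follows that

$$\Phi(c,r)=|r|^{1/2}\,\bigl|S\,p_{c,r}(A)^{-1}u\bigr|. \tag{3}$$

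Note that $s\ge1$, and start from the triangle $(0,2s)$. The Neumann series gives

$$S\,p_{0,2s}(A)^{-1}u=-(2s)^{-3}(1+\theta),\qquad|\theta|\le\frac s{8s^3-1}\le\frac17 .$$

Therefore

$$\Phi(0,2s)\ge\tfrac67(2s)^{-5/2}. \tag{4}$$

In each round, evaluate $F$ on $c+r\Lambda$ and move to a neighbour of largest potential. Stop at the first of the following events.

1. An evaluation point is an eigenvalue of $A$.
2. An evaluation gives $|F(w)|\ge s/\eta$. Return $p(z)=z-w$.
3. The current triangle has $\Phi(c,r)\ge s\eta^{-3}$. Return $p=p_{c,r}$.

By Lemma 4 and (4), the algorithm stops within $3\log_2(1/\eta)+\frac72\log_2s+4$ rounds. Each round uses a bounded number of evaluations and operations.

In case 2, $\|(A-w)^{-1}u\|\ge|F(w)|/s\ge1/\eta$.

In case 3, $|F|<s/\eta$ at the three vertices. So $s\eta^{-3}\le\Phi<s\eta^{-1}|r|^{-3/2}$, which forces $|r|<1$. Then (3) gives $\|p(A)^{-1}u\|\ge\eta^{-3}$.

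For the last assertion, let $w_0,\dots,w_{d-1}$ be the roots of $p$. Put $v_0=u$ and $v_{k+1}=(A-w_k)^{-1}v_k$. Since $\|v_d\|\ge\eta^{-d}$, some $k$ has $\|v_{k+1}\|\ge\|v_k\|/\eta$. Take $z=v_{k+1}/\|v_{k+1}\|$ and $\lambda=w_k$. $\blacksquare$

### Proof of Theorem 1

We use a standard identity, also central in [3]. Let $p$ be monic of degree $d<n$, and let $p(H)=QR$. Then $p(\widehat H)=RQ$, whose last row has norm $|R_{nn}|$. The $(n,n-d)$ entry of $p(\widehat H)$ is the product of the last $d$ subdiagonal entries of $\widehat H$. Hence

$$\mu(\widehat H)^d\le|R_{nn}|. \tag{5}$$

If $p(H)$ is invertible, then $e_n^Tp(H)^{-1}=R_{nn}^{-1}e_n^TQ^*$. So $|R_{nn}|=\|e_n^Tp(H)^{-1}\|^{-1}$.

Now let $\mu=\mu(H)\in(0,1]$. The strategy applies Theorem 3 with $A=H^T$, $u=e_n$ and $S=e_n^T$. Each evaluation of $F$ is one Hessenberg solve and costs $O(n^2)$.

*The case $n\ge4$.* Take $\eta=\mu^2/2$. If a polynomial $p$ is returned, use it as the shift polynomial. Then (5) gives $\mu(\widehat H)\le\eta$. If an eigenvalue $w$ is hit, use $p(z)=z-w$. The first $n-1$ columns of $H-w$ are independent, so $R_{nn}=0$ and $\mu(\widehat H)=0$.

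*The case $n\in\{2,3\}$.* Take $\eta=\mu^4/18$. Theorem 3 gives $\lambda$ with $\sigma_{\min}(H-\lambda)\le\eta$. Use $p(z)=z-\lambda$. Since $|\lambda|\le2$, we have $\|H-\lambda\|\le3$ and $|\det(H-\lambda)|\le9\eta$.

For $j<n$, the first $j-1$ columns of $H-\lambda$ vanish in row $j+1$. So $|R_{jj}|\ge|h_{j+1,j}|\ge\mu$. Therefore $|R_{nn}|\le9\eta/\mu^2=\mu^2/2$, and (5) applies.

In both cases $\mu(\widehat H)\le\mu^2/2$, and the step costs $O(n^2\log(2/\mu))$. The numbers $\ell_t=\log_2(2/\mu(H_t))$ thus satisfy $\ell_0\ge1$ and $\ell_{t+1}\ge2\ell_t$. This gives the bound on the number of steps. The sum of $\ell_t$ over all $t$ with $\mu(H_t)>\delta$ is at most $2\log_2(2/\delta)$, which gives the bound on the cost. $\blacksquare$

## 4. One deflation in floating point

Rounding errors may prevent an ordinary QR sweep from decoupling, even when its shifts would succeed in exact arithmetic. We therefore build the sweep from the computed solutions of the shifted systems.

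Mastronardi and Van Dooren [13] construct perfect-shift QR steps in this way, from an eigenvector with a small scaled residual. We use three vectors that need not be eigenvectors, and prove that the required residual and independence bounds always hold.

**Conventions.** Let $\varepsilon$ be the unit roundoff. Let $\eta\le1/16$ be a power of two, put $P=1/\eta$, and consider matrices of order at most $P$. A quantity is

- *moderate* if its norm is at most $P^C$;
- *negligible* if its norm is at most $P^C\varepsilon$.

Here $C$ denotes an absolute constant. Each estimate below follows from earlier ones by a fixed number of products and by sums of moderately many terms, so only finitely many exponents occur. We take $\varepsilon=P^{-C_0}$ for a sufficiently large absolute integer $C_0$. Every negligible quantity is then smaller than each of the finitely many powers of $\eta$ with which it is compared.

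We use the standard error bounds for inner products and for products with unitary matrices. We also use the following fact [12, Theorem 19.4 and the discussion after it], which holds in complex arithmetic with adjusted constants.

> Householder QR of a matrix $W$ of bounded size returns an upper trapezoidal $\widehat R$ and a matrix within $O(\varepsilon)$ of an exactly unitary $Z$, such that $W+\Delta W=Z\widehat R$. Each column of $\Delta W$ has norm $O(\varepsilon)$ times the norm of the same column of $W$.

**Proposition 5.** *Let $H$ be a stored Hessenberg matrix of order $n$, with $2\le n\le P$, $\|H\|\le1$ and $\mu(H)\ge\eta$. In $O(n^2\log P)$ floating-point operations one can compute, each to accuracy $O(\varepsilon)$, a sequence of $O(n)$ unitary transformations acting on at most four coordinates each, whose product $Q$ has the following properties.*

1. *The entries of $Q^*HQ$ in positions $(i,j)$ with $j+2\le i<n$ are negligible.*
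2. *The first $n-1$ entries of the last row of $Q^*HQ$ form a vector of norm at most $2\eta$ plus a negligible quantity.*

The rest of this section proves the proposition. For a row vector $y$, write $y_{\le j}=(y_1,\dots,y_j)$, and let $y_{\le n+1}=y$.

### 4.1 The shifted solves

Let $w$ be moderate and known to negligible error. Use Hyman's recurrence:

$$y_1=1,\qquad y_{j+1}=-\frac1{h_{j+1,j}}\sum_{i\le j}y_i(H-w)_{ij}\quad(j<n),\qquad\chi=\sum_{i\le n}y_i(H-w)_{in}.$$

Column $j$ of $H-w$ meets only $y_{\le j+1}$. The error bound for inner products therefore shows that the computed $y$ and $\chi$ satisfy

$$y(H-w)=\chi e_n^T+\rho,\qquad|\rho_j|\le\nu\,\|y_{\le j+1}\|\quad(1\le j\le n), \tag{6}$$

with $\nu$ negligible. The error in $w$ contributes a negligible multiple of $|y_j|$ to $\rho_j$, so (6) holds with the exact $w$.

Call $w$ *terminal* if the test $|\chi|\le\eta\|y\|$ succeeds in floating point. In that case

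$$\|y(H-w)\|\le2\eta\|y\|. \tag{7}$$

Otherwise let $x=y/\chi$ be the exact quotient of the stored quantities, and *define* $F(w)=x_n$. Then

$$\|x\|\le2P,\qquad x(H-w)=e_n^T+\text{negligible}. \tag{8}$$

We do not claim that $x$ is close to $e_n^T(H-w)^{-1}$ in general.

### 4.2 The search

**Lemma 6.** *In $O(n^2\log P)$ operations one can find:*

- *moderate points $w_0,w_1,w_2$ such that $1/|w_k-w_l|$ is moderate for $k\ne l$;*
- *stored nonzero rows $y^{(k)}$ that satisfy (6) with $w=w_k$;*
- *to negligible error, a unit row $z=\sum_ka_k\,y^{(k)}/\|y^{(k)}\|$ with moderate coefficients $a_k$, such that $\|z(H-\lambda)\|\le2\eta$ for some $\lambda\in\{w_0,w_1,w_2\}$.*

*Proof.* Start from the triangle $(0,2)$ and run the recurrence at its vertices. In each round, keep the stored results at the three vertices of the current triangle $(c,r)$, and run the recurrence at all other points of $c+r\Lambda$. Stop if a terminal point has been found. Otherwise move to the neighbour of largest computed potential, and stop if that computed potential is at least $4P^3$.

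Let $t_*=\lceil\log_{3/2}(35P^3)\rceil$. Each round multiplies $|r|$ by a factor in $[1/1040,16]$ and moves $c$ by at most $16|r|$. So during the first $t_*$ rounds, all centres, radii and reciprocal radii are moderate. Here $c$ and $r$ are the exact values determined by the moves made. Their floating-point copies come from $O(t_*)$ multiplications and additions, and have negligible error. Section 4.1 therefore applies. Since $|F|\le2P$, all potentials are computed with negligible error.

Suppose no terminal point occurs. At the initial vertices $\|(H-w)^{-1}\|\le1$, so by (8) the value $F(w)$ differs negligibly from $e_n^T(H-w)^{-1}e_n$. With $s=1$, the right side of (4) exceeds $0.15$. The initial potential is thus at least $1/7$.

Lemma 4 applies to the values of $F$ in each round, whatever they are. Allowing for the negligible error in selecting the maximum, each round multiplies $\Phi$ by at least $3/2$. After $t_*$ rounds we would have $\Phi\ge5P^3$. Hence the search stops within $t_*$ rounds, at cost $O(n^2\log P)$. There are two cases.

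*A terminal point $w$ was found.* It is a vertex of the initial triangle or of a tile in the current round. Let $w_0,w_1,w_2$ be the vertices of that triangle. Take $\lambda=w$ and $z=y/\|y\|$, where $y$ is the row computed at $w$. The residual bound is (7).

*The potential became large.* Let $w_0,w_1,w_2$ be the vertices of the final triangle $(c,r)$, and let $x^{(k)}$ be the corresponding rows in (8). We have $3P^3\le\Phi(c,r)\le2P|r|^{-3/2}$, so $|r|\le1$. Form the divided differences

$$v_1=x^{(0)},\qquad v_2=\frac{x^{(1)}-x^{(0)}}{w_1-w_0},\qquad v_3=\frac1{3r^2}\sum_k\omega^kx^{(k)} .$$

They are computed with negligible error. The last entry of $v_3$ is $\varphi(c,r)/r^2$, so $\|v_3\|\ge3P^3$. Also $\|v_1\|\le2P$.

By (8), $x^{(k)}(H-w_l)=e_n^T+(w_k-w_l)x^{(k)}+\text{negligible}$. Taking divided differences gives

$$v_2(H-w_1)=v_1+\text{negligible},\qquad v_3(H-w_2)=v_2+\text{negligible}.$$

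If the computed norm of $v_2$ is at least $2P^2$, take $z=v_2/\|v_2\|$ and $\lambda=w_1$. Otherwise take $z=v_3/\|v_3\|$ and $\lambda=w_2$. Either way, the residual is at most $\eta$ plus a negligible quantity. The coefficients $a_k$ are moderate because $\|x^{(k)}\|$ and $1/|r|$ are moderate and the chosen vector has norm at least one. $\blacksquare$

### 4.3 Independence of the initial segments

For $3\le m\le n$, let $Y_m$ be the $3\times m$ matrix with rows $y^{(k)}_{\le m}/\|y^{(k)}_{\le m}\|$.

**Lemma 7.** *The quantity $1/\sigma_{\min}(Y_m)$ is moderate, uniformly in $m$.*

*Proof.* Let $j<n$ and $y=y^{(k)}$. Component $j$ of (6) gives

$$\eta\,|y_{j+1}|\le(1+|w_k|)\|y_{\le j}\|+\nu\|y_{\le j+1}\| .$$

Since $\nu\le\eta/2$, there is a moderate $M$ with

$$\|y^{(k)}_{\le j+1}\|\le M\|y^{(k)}_{\le j}\|. \tag{9}$$

Let $K_j(w)$ be the leading $(j+1)\times j$ block of $H-w$. The first $j$ components of (6) give

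$$y^{(k)}_{\le j+1}K_j(w)=(w_k-w)\,y^{(k)}_{\le j}+\rho^{(k)}_{\le j},\qquad\|\rho^{(k)}_{\le j}\|\le\sqrt n\,\nu\,\|y^{(k)}_{\le j+1}\| . \tag{10}$$

Let $\beta=(\beta_0,\beta_1,\beta_2)$ be a unit row. After relabelling, $|\beta_0|\ge1/2$. Two applications of (10) give

$$\beta Y_m\,K_{m-1}(w_1)K_{m-2}(w_2)=\beta_0(w_0-w_1)(w_0-w_2)\frac{y^{(0)}_{\le m-2}}{\|y^{(0)}_{\le m}\|}+\text{negligible}.$$

By (9) and the separation of the $w_k$, the right side has norm at least $P^{-C}$ for an absolute $C$. The two matrices $K_{m-1}(w_1)$ and $K_{m-2}(w_2)$ are moderate. Hence $1/\|\beta Y_m\|$ is moderate. $\blacksquare$

Inequality (9) is used only twice, because there are only three shifts. This is why the precision stays logarithmic.

### 4.4 The sweep

Let $X$ be the $3\times n$ matrix with rows $y^{(k)}$. For $j=1,\dots,n-3$, choose a unitary $Q_j$, acting on coordinates $j,\dots,j+3$, that annihilates column $j$ of the current $X$. Then replace $X$ by $XQ_j$. To do this, apply Householder QR to the conjugate transpose of the current $3\times4$ block, with its four coordinates in reverse order. We write $Q_j$ for the exactly unitary matrix supplied by the fact quoted above.

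Put $Q'=Q_1\cdots Q_{n-3}$, with $Q'=I$ if $n\le3$. Let $q_j$ be its columns. For $j\le n-3$ we have $q_j=Q_1\cdots Q_je_j$, which is supported on the first $j+3$ coordinates.

The first $j$ steps act only on the first $j+3$ entries of each row of $X$. Each step adds to each row an error of $O(\varepsilon)$ times the current norm of those entries. After step $j$, the computed column $j$ is zero. Adding the errors gives

$$|y^{(k)}q_j|\le O(n\varepsilon)\,\|y^{(k)}_{\le j+3}\|\qquad(j\le n-3). \tag{11}$$

**Lemma 8.** *Let $G=Q'^*HQ'$. The entries $g_{ij}$ with $j\le n-4$ and $i\ge j+2$ are negligible.*

*Proof.* Fix $j\le n-4$ and put $m=j+4$. Identify vectors supported on the first $m$ coordinates with vectors in $\mathbb C^m$. The first $m$ columns of $Q_1\cdots Q_{j+1}$ form an orthonormal basis of $\mathbb C^m$. They are $q_1,\dots,q_{j+1}$ and three further columns, which we collect in a matrix $V$.

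By (11), $Y_mq_i$ is negligible for $i\le j+1$. We also have

$$(Y_mV)(Y_mV)^*=Y_mY_m^*-\sum_{i\le j+1}(Y_mq_i)(Y_mq_i)^* .$$

So Lemma 7 shows that the $3\times3$ matrix $Y_mV$ has a moderate inverse.

Since $H$ is Hessenberg, $Hq_j\in\mathbb C^m$. Since $j+3<n$, we have $e_n^Tq_j=0$, and (6) gives

$$y^{(k)}Hq_j=w_k\,y^{(k)}q_j+\rho^{(k)}q_j .$$

Both terms on the right are negligible multiples of $\|y^{(k)}_{\le m}\|$. For the first this is (11). For the second it follows from (6) and the support of $q_j$. Thus $Y_mHq_j$ is negligible.

Now write

$$Hq_j=\sum_{i\le j+1}g_{ij}q_i+Vb .$$

Apply $Y_m$ and use $|g_{ij}|\le1$. It follows that $Y_mVb$ is negligible, and hence so is $b$. Finally, $\sum_{i\ge j+2}|g_{ij}|^2=\|b\|^2$. $\blacksquare$

### 4.5 Completion of the proof of Proposition 5

By (11) and the form of $z$ in Lemma 6, all but the last $\min(n,3)$ entries of $zQ'$ are negligible. Compute $zQ'$ to negligible error. From its last $\min(n,3)$ entries, construct a Householder transformation $Q''$ on those coordinates such that

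$$zQ'Q''=\tau e_n^T+\text{negligible},\qquad|\tau|=1 .$$

Put $G'=(Q'Q'')^*H(Q'Q'')$. Since $\|z(H-\lambda)\|\le2\eta$, the last row of $G'$ differs from $\lambda e_n^T$ by at most $2\eta$ plus a negligible quantity. This is property 2. If $n\le3$, property 1 is vacuous and we are done.

Let $n\ge4$. In a column $j\le n-4$, the passage from $G$ to $G'$ mixes only rows $n-2,n-1,n$. Those entries are negligible by Lemma 8. So property 1 holds for $G'$, except possibly at position $(n-1,n-3)$.

Compute $G'$ to negligible error, and eliminate that entry by one unitary similarity on coordinates $n-2$ and $n-1$. In columns $j\le n-4$, this again mixes only negligible entries. It also preserves the norm of the first $n-1$ entries of the last row. Both properties now hold.

There are $O(n)$ transformations, and applying one to a dense matrix costs $O(n)$. The cost after Lemma 6 is therefore $O(n^2)$. $\blacksquare$

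## 5. Proof of Theorem 2

Let $\eta$ be the largest power of two not exceeding $\delta/(8n)$, and let $P=1/\eta$. Work with $\varepsilon=P^{-C_0}$, that is, with $O(\log(n/\delta))$ mantissa bits.

Round $A/2$ and reduce it to Hessenberg form by Householder transformations. This costs $O(n^3)$ and has negligible backward error [12, Chapter 19]. Then repeat the following two steps until the matrix is triangular, accumulating all transformations in $U$.

1. Set to zero every subdiagonal entry whose computed modulus is at most $2\eta$. Each such entry has modulus at most $3\eta$. Each remaining nonzero subdiagonal entry has modulus at least $\eta$.
2. If a maximal unreduced diagonal block of order at least two remains, apply Proposition 5 to it. Apply the resulting transformations to the full rows and columns. Within the block, set to zero the entries below the subdiagonal and the last subdiagonal entry. By Proposition 5, this zeroing changes the matrix by at most $3\eta$ in norm.

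The matrix is Hessenberg after each step. Existing zero subdiagonal entries stay exactly zero, because each transformation acts inside one unreduced block. Each zeroing event creates a new zero on the subdiagonal, so there are at most $n-1$ such events.

All errors are propagated by unitary similarities, so they add. There are $O(n^2)$ small transformations in total, and their combined rounding error is negligible. At every stage, the stored matrix is therefore exactly unitarily similar to $A/2+\Delta$, where

$$\|\Delta\|\le3n\eta+\text{negligible}\le\tfrac38\delta+\text{negligible}<\tfrac12 .$$

By induction, every diagonal block has norm at most one. This justifies each use of Proposition 5.

The stored $U$ differs negligibly from the exact unitary product. Let $T$ be twice the final triangular matrix. Then

$$\|A-UTU^*\|\le\tfrac34\delta+\text{negligible}\le\delta,\qquad\|U^*U-I\|\le\delta .$$

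There are at most $n-1$ calls to Proposition 5. Each costs $O(n^2\log P)$, including the updates of the full matrix and of $U$. The total is $O(n^3\log(n/\delta))$. $\blacksquare$
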